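\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand\G{\mathbf{G}}
\newcommand\Par{\mathbf{P}}
\newcommand\U{\mathbf{U}}
\newcommand\B{\mathbf{B}}
\newcommand\Z{\mathbf{Z}}
\newcommand\Q{\mathbf{Q}}
\newcommand\R{\mathbf{R}}
\newcommand\C{\mathcal{C}}
\newcommand\OS{\mathcal{O}_S}
\newcommand\Comm{\mathrm{Comm}}
\newcommand\den{\mathrm{den}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Topological rigidity of asymptotic cones for nonuniform lattices in products of rank one groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that irreducible nonuniform lattices in products of two or more rank one simple groups, real or $p$-adic, are classified up to commensurability by the topology of any one asymptotic cone. For instance, no cone of $PSL_2(\Z[\frac1p])$ is homeomorphic to a cone of $PSL_2(\Z[\frac1q])$ when $p\ne q$. We deduce that every sublinear bilipschitz equivalence of such a lattice is sublinearly close to a commensurator, and that the lattice is characterized among all finitely generated groups by its sublinear bilipschitz type.
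\end{abstract}

\section{Introduction}

The quasi-isometries of an irreducible nonuniform lattice usually come from its commensurators. This was proved by Schwartz in rank one \cite{S1}, by Farb and Schwartz for Hilbert modular groups \cite{FS,S2}, and by Eskin in higher rank \cite{E}; see also Dru\c{t}u \cite{D}. In the $S$-arithmetic setting it was proved by Taback for $PSL_2(\Z[\frac1p])$ \cite{Ta}, and by Wortman in the absence of rank one factors \cite{W}.

One can ask how much of this rigidity is retained by an asymptotic cone, or by Cornulier's sublinear bilipschitz equivalences \cite{C2}, in which the additive error is allowed to grow. The known results rest on the theorem of Kleiner and Leeb that a homeomorphism between cones of irreducible higher rank symmetric spaces is a homothety \cite{KL}. The closest to ours is due to Grayevsky \cite{G}: a finitely generated group sublinearly bilipschitz equivalent to a lattice in a real semisimple group $G$ \emph{without rank one factors} maps onto a lattice in $G$ with finite kernel.

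Here we treat the case in which \emph{every} factor has rank one. The ambient cone is then a product of $\R$-trees, whose bilipschitz type depends only on the number of factors \cite{DP}. So the cones of uniform lattices carry no further information. The cusp groups may be equally uninformative. Taback separates the groups $PSL_2(\Z[\frac1p])$ by applying the theorem of Farb and Mosher \cite{FM} to their Baumslag--Solitar cusp groups, but these cusp groups all have bilipschitz cones \cite[\S9]{C1}. We show that the way in which the cusps are packed together nevertheless determines the lattice.

\subsection{Statement of Results}

By a \emph{rank one group} we mean the group of points of a simple adjoint algebraic group of rank one over $\R$, $\mathbf C$ or a finite extension of $\Q_p$. Throughout, $\Gamma$ and $\Gamma'$ are irreducible nonuniform lattices in products of at least two rank one groups. Examples are the groups $PSL_2(\OS)$ with $|S|\ge2$, and the irreducible nonuniform lattices in $PSO(n,1)^k$ and $PU(n,1)^k$ with $k\geq 2$.

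\medskip\noindent
{\bf Theorem A (Main Theorem).} {\it If some asymptotic cone of $\Gamma$ is homeomorphic to some asymptotic cone of $\Gamma'$, then $\Gamma$ and $\Gamma'$ are abstractly commensurable.}

\medskip
The two cones may be formed with different ultrafilters and scales, and no metric hypothesis is placed on the homeomorphism. The proof recovers the number field, the algebraic group and the set of places. In fact every homeomorphism between the cones is algebraic (Theorem \ref{thm:alg}). This gives the next two results, in which SBE stands for sublinear bilipschitz equivalence.

\medskip\noindent
{\bf Theorem B (Sublinear commensurator rigidity).} {\it Every SBE of $\Gamma$ is sublinearly close to a unique commensurator. Thus $\Comm(\Gamma)\to SBE(\Gamma)$ is an isomorphism.}

\medskip\noindent
{\bf Theorem C (Sublinear characterization).} {\it Let $\Lambda$ be a finitely generated group which admits an SBE to $\Gamma$. Then $\Lambda$ has a finite normal subgroup $N$ such that $\Lambda/N$ is abstractly commensurable to $\Gamma$.}

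\medskip
In particular Theorem C applies to any group quasi-isometric to $\Gamma$.

\subsection{An outline of the proofs}

\noindent
{\bf Step 1 (The cone).} A cone $Y$ of $\Gamma$ is a product of $\R$-trees $T_v$ with a family of disjoint open horoballs removed. The tree $T_v$ carries an action of a simple group $G_v^+$ over a valued field $F_v$.

\medskip\noindent
{\bf Step 2 (The Extension Theorem).} A homeomorphism $Y\to Y'$ extends to a product of homotheties $f_v$ of the trees, and this extension matches up the horoballs.

\medskip\noindent
{\bf Step 3 (The Local Lemma).} Two horoballs which touch the same point cannot leave it in the same direction. This discreteness forces $f_v$ to conjugate one central unipotent element of $\Gamma$ to an isometry which is algebraic on a half-tree.

\medskip\noindent
{\bf Step 4 (Algebraicity).} The lattice is dense in each factor, so the half-tree can be moved and enlarged at will. It follows that $f_v$ conjugates $G_v^+$ to its counterpart. A theorem of Borel and Tits then supplies a field isomorphism, and Theorem A follows.

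\medskip\noindent
{\bf Step 5 (From cones to maps).} When the homeomorphism is a limit of self-maps of $\Gamma$, the field isomorphism comes from an automorphism of the number field. Comparing consecutive scales gives Theorems B and C.

\section{Preliminary material}

\subsection{Asymptotic cones and sublinear maps}\label{sec:cones}

Fix a nonprincipal ultrafilter $\omega$ and scales $d_n\to\infty$. Statements about sequences are understood to hold for $\omega$-almost every $n$. The asymptotic cone of a pointed space $(X,o)$ consists of the sequences with $d(o,x_n)=O(d_n)$. It has the metric $\lim_\omega d(x_n,y_n)/d_n$, points at distance zero being identified.

We use the standard \emph{saturation} property of cones, which is a diagonal argument. Suppose that countably many unknown points, each confined to a bounded set, are subject to countably many non-strict inequalities. Suppose that these concern distances to one another, to given points, or to the cone of a given subset. If every finite set of the inequalities can be satisfied with arbitrarily small error, then all can be satisfied at once.

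Write $|x|$ for word length. A map $f:\Lambda\to\Gamma$ is an \emph{SBE} if there are $\kappa\ge1$ and a nondecreasing function $u(r)=o(r)$ such that
\[
\kappa^{-1}d(x,y)-u(|x|+|y|)\le d(fx,fy)\le\kappa\, d(x,y)+u(|x|+|y|)
\]
and $d(\gamma,f(\Lambda))\le u(|\gamma|)$ for all $x,y\in\Lambda$ and $\gamma\in\Gamma$. Two maps $f,g$ are \emph{sublinearly close} if $d(fx,gx)=o(|x|)$. An SBE has an inverse up to this relation, and induces a bilipschitz homeomorphism of every cone based at the identity \cite{C2}. The classes of self-SBEs form the group $SBE(\Gamma)$.

\subsection{The lattices}

By the arithmeticity theorem and the compactness criterion \cite{M}, we may replace $\Gamma$ by a commensurable group of the following form. Let $K$ be a number field. Let $S$ be a finite set of places containing the infinite ones, with $s=|S|\ge2$. Let $\G$ be a connected absolutely simple adjoint $K$-group which has rank one over $K$ and over $K_v$ for each $v\in S$. We view $\G$ as a matrix group through a $K$-basis of its Lie algebra $\mathfrak g$, and put $\Gamma=\G(\OS)$. Primes denote the corresponding objects for $\Gamma'$.

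Absolute values are normalized so that the product formula holds. We write $h(a)=\sum_v\log^+|a|_v$ for the height, and $\|g\|_v$ for the largest absolute value of an entry of $g$. Let $\Par$ be a proper parabolic $K$-subgroup with unipotent radical $\U$, and let $\B=\G/\Par$.

By Mostow--Prasad--Margulis rigidity, $\Comm(\Gamma)$ is the group of pairs consisting of an automorphism $\sigma_0$ of $K$ preserving $S$ and a $K$-isomorphism ${}^{\sigma_0}\G\to\G$. It contains $\G(K)$ with finite index and acts faithfully on $\B(K)$. Since $\B(K)$ is Zariski dense, there is a finite set $\Xi\subset\B(K)$ whose pointwise stabilizers in $\G$ and in $\Comm(\Gamma)$ are trivial. The orbit map $\G\to\B^\Xi$ is then an immersion defined over $K$. Hence for fields $K\subset k\subset F$,
\begin{equation}\label{eq:rational}
g\in\G(F)\ \text{ and }\ g\,\Xi\subset\B(k)\quad\Longrightarrow\quad g\in\G(k).
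\end{equation}

\subsection{Two theorems on simple groups}

For a field $F\supset K$, let $\G(F)^+$ be the normal subgroup of $\G(F)$ generated by $\U(F)$ and an opposite group $\U^-(F)$ (see \cite[\S6]{BT}).

\begin{theorem}[\cite{Ti}]\label{thm:tits}
A nontrivial subgroup of $\G(F)$ normalized by $\G(F)^+$ contains $\G(F)^+$.
\end{theorem}

\begin{theorem}[\cite{BT}]\label{thm:BT}
Every isomorphism $\G(F)^+\to\G'(F')^+$ has the form $\iota\circ\sigma$, where $\sigma:F\to F'$ is a field isomorphism and $\iota:{}^\sigma\G\to\G'$ is an $F'$-isomorphism of algebraic groups.
\end{theorem}

\section{The geometry of the cone}

\subsection{Horoballs}

Let $X_v$ be the symmetric space or Bruhat--Tits tree of $\G(K_v)$. Its boundary is $\B(K_v)$. Scale its metric so that $p\in\Par(K_v)$ shifts the Busemann function at $\Par$ by the logarithm of $|\det(p|\mathrm{Lie}\,\U)|_v$. Give $X=\prod_{v\in S}X_v$ the sum metric and a basepoint $o$. The group $\Comm(\Gamma)$ acts on $X$ by isometries, possibly permuting factors. Since $s\ge2$, the orbit map $\Gamma\to X$ is a quasi-isometric embedding \cite{LMR}.

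Reduction theory in $K$-rank one \cite{Bo} attaches to each $\xi\in\B(K)$ a function $b_\xi(x)=\sum_v\beta_{\xi,v}(x_v)$, where $\beta_{\xi,v}$ is a Busemann function decreasing towards $\xi$. These functions satisfy $b_{\gamma\xi}\circ\gamma=b_\xi$ for $\gamma\in\Gamma$. The horoballs $\{b_\xi<0\}$ are pairwise disjoint, and $\Gamma$ acts cocompactly on their complement.

The cone of $X$ is a product $T=\prod T_v$ of geodesically complete $\R$-trees. We write $T^v$ for the product of the factors other than $T_v$, and $x^v$ for the corresponding coordinates of $x$. The cone of $\Gamma$ is bilipschitz to the cone $Y\subset T$ of the orbit $\Gamma o$. The group $\Gamma^\omega$ of sequences with $|\gamma_n|=O(d_n)$ acts on $T$, and $Y=\Gamma^\omega o$.

A \emph{cusp} is a sequence $\xi=(\xi_n)$ in $\B(K)$ with $b_{\xi_n}(o)=O(d_n)$, and $\C$ is the set of cusps. A cusp determines an end of each $T_v$, also denoted $\xi$. It also determines a function $b_\xi=\lim_\omega b_{\xi_n}/d_n$ on $T$, which is again a sum of Busemann functions $\beta_{\xi,v}$. The sets $H_\xi=\{b_\xi<0\}$ are open and disjoint, and
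\[
Y=T-\bigcup_{\xi\in\C}H_\xi .
\]
We say that $\xi$ \emph{touches} $y$ if $b_\xi(y)=0$. Every constant cusp touches $o$. Put $D(x)=d(x,Y)$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item If $x\in H_\xi$ then $D(x)=-b_\xi(x)$. For any $w\in S$, a nearest point of $Y$ can be reached by changing only the coordinate $x_w$.
\item Distinct cusps touching $y$ lie in distinct directions from $y_v$, for every $v$.
\item Every cusp is a $\Gamma^\omega$-translate of a constant cusp. If $\xi$ touches $y$, there is $\gamma\in\Gamma^\omega$ with $\gamma y=o$ and $\gamma\xi$ constant.
\end{enumerate}
\end{lemma}

\begin{proof}
For 1, move $x_w$ away from $\xi$ until $b_\xi=0$. By disjointness the point reached lies in no horoball. For 2, moving $y_v$ in a common direction would enter both horoballs. For 3, choose $\gamma_n$ taking a point of the horosphere of $\xi_n$ nearest to $o$ (respectively to $y_n$) into a fixed compact set. Only finitely many horospheres meet this set.
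\end{proof}

As $s\ge2$, the set $Y$ projects onto each $T_v$. So at every point of $T_v$ infinitely many directions lead to cusps. Also, for distinct constant cusps $\xi_1,\xi_2,\xi_3$ and $\gamma\in\Gamma^\omega$,
\begin{equation}\label{eq:median}
(\gamma o)_v\ \text{ is the center of the tripod with ends }\gamma\xi_1,\gamma\xi_2,\gamma\xi_3 .
\end{equation}

\subsection{The fields}\label{sec:fields}

For a sequence $a=(a_n)$ in $K_v$ put $\ell(a)=\lim_\omega\log|a_n|_v/d_n$. The sequences with $\ell<\infty$, modulo those with $\ell=-\infty$, form a valued field $F_v\supset K_v$. (For cones and such fields see \cite{KT}.) For a vector or matrix, $\ell$ denotes the maximum over the entries.

Let $L$ be the field of sequences in $K$ with $h(a_n)=O(d_n)$, and $k$ the subfield with $h(a_n)=o(d_n)$. Let $R\subset L$ be the ring of sequences in $\OS$. The field $L$ embeds in every $F_v$. It is generated by $K$ together with its sequences of rational integers, and its elements algebraic over $\Q$ are exactly those of $K$. By Lemma \ref{lem:basic} we have $\C\subset\B(L)$, and the cusps touching $o$ lie in $\B(k)$.

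The distance $d(o_v,go_v)$ is comparable to $\log\|g\|_v$, up to additive constants. So the sequences in $\G(K_v)$ with $\ell<\infty$ act on $T_v$ through their image $G_v$ in $\G(F_v)$. An element $g$ fixes $o_v$ exactly when $\ell(g)\le0$. If $\ell(g-1)<0$, then $g$ fixes a ball about $o_v$ of radius proportional to $|\ell(g-1)|$.

Visual metrics on $\B(K_v)$ are bi-H\"older equivalent to the projective metric. So the ends of $T_v$ embed equivariantly in $\B(F_v)$. In particular $G_v$ acts faithfully on $T_v$. Using the exponential map, we see that $G_v$ contains $G_v^+=\G(F_v)^+$.

\begin{lemma}\label{lem:dense}
The group $\Gamma^\omega\cap\U(L)$ is dense in $\U(F_v)$. Every element of $G_v^+$ agrees, on any given bounded subset of $T_v$, with an element of $\Gamma^\omega$.
\end{lemma}

\begin{proof}
Choose an $S$-unit $\epsilon$ with $|\epsilon|_v<1$. Since $\OS$ is cocompact in $\prod_S K_w$, for $x\in K_v$ and $m\geq0$ there is $y\in\OS$ at bounded distance from $(\epsilon^{-m}x,0,\dots,0)$. Then $\epsilon^my$ is within $O(|\epsilon|_v^m)$ of $x$, and has height $O(1+m+\log^+|x|_v)$. Hence $R$ is dense in $F_v$. The group $\Gamma$ contains the exponential of an $\OS$-lattice in $\mathrm{Lie}\,\U$, so the first claim follows. The same holds for $\U^-$, which gives the second.
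\end{proof}

\subsection{Unipotent elements}\label{sec:unip}

Denote the cusp $\Par$ by $\infty$, and the opposite $K$-parabolic containing $\U^-$ by $0$. Let $\mathbf A$ be the one-dimensional split torus which they share. Write $\mathrm{Lie}\,\U=\mathfrak u_1\oplus\mathfrak u_2$, where $\mathbf A$ acts with weights $\alpha$ and $2\alpha$, and $\mathfrak u_2$ may be zero.

The group $\U(F_v)$ acts simply transitively on the ends of $T_v$ other than $\infty$, and transitively on each horocycle centered at $\infty$. For $u=\exp(X_1+X_2)$ with $X_i\in\mathfrak u_i\otimes F_v$, put
\[
\nu(u)=\max\big(\ell(X_1),\tfrac12\ell(X_2)\big).
\]
Parametrize the line from $0$ to $\infty$ by $p_t=a\,o_v$, where $a\in\mathbf A(F_v)$ and $t=\ell(\alpha(a))$. Considering $a^{-1}ua$ shows that
\begin{equation}\label{eq:fix}
u\text{ fixes }p_t\iff \nu(u)\le t .
\end{equation}
Let $B_t$ be the component of $T_v-\{p_t\}$ in the direction of $0$. Its ends are the points $u\cdot0$ with $\nu(u)<t$. Every bounded set lies in some $B_t$. The subgroup $U^0=\{\nu<0\}$ of $\U(F_v)$ is defined equally by $\ell(u-1)<0$. So it is open, it is normalized by the elements of $\U(F_v)$ fixing $o_v$, and each of its elements fixes a neighborhood of $o_v$.

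Choose a nonzero $K$-vector $Z$ of highest weight in $\mathrm{Lie}\,\U$. Scale it so that $z(a)=\exp(aZ)$ lies in $\Gamma$ for all $a\in\OS$, and put $z=z(1)$. The elements $z(a)$ are central in $\U$. There is a $K$-homomorphism $SL_2\to\G$ taking the upper unipotent matrix with entry $a$ to $z(a)$, the lower unipotent matrices into $\U^-$, and the diagonal matrices into $\mathbf A$. The image $a_\theta\in G_v^+$ of $\mathrm{diag}(\theta,\theta^{-1})$ satisfies
\begin{equation}\label{eq:torus}
a_\theta\, z\,a_\theta^{-1}=z(\theta^2),\qquad a_\theta B_0=B_t,
\end{equation}
where $t$ is a fixed positive multiple of $\ell(\theta)$.

\subsection{Rays which avoid the horoballs}

A \emph{$v$-segment} is a nondegenerate segment of $T$ along which only the $v$-coordinate varies. A \emph{box} is a product of compact segments, possibly degenerate, and a \emph{flat} is a product of lines.

\begin{lemma}\label{lem:ray}
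Let $p\in T_v$, let $E\subset T^v$ be separable, and let finitely many directions at $p$ be given. There is a ray $r$ from $p$, in none of these directions, such that
\[
D(r(t),e)\le\max\big(0,D(p,e)-t\big)\qquad(t\ge0,\ e\in E).
\]
\end{lemma}

\begin{proof}
First let $E$ be finite and let $\epsilon>0$. Build a ray in steps of length $\epsilon$. At the start of a step, each point $(r(t),e)$ lies in at most one horoball. Since $T_v$ has infinite valence, we may continue without backtracking, in a direction leading to none of the corresponding cusps. At the first step we also avoid the given directions. During a step the depth in each of these horoballs falls at unit speed, and the depth in any other horoball is at most $\epsilon$. By induction $D(r(t),e)\le\max(\epsilon,D(p,e)-t)$.

Avoiding the direction of a point $q$ is the condition $d(q,r(t))=d(q,p)+t$. So saturation applies to the points $r(t)$ with $t$ rational and a countable dense subset of $E$. The lemma follows by continuity.
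\end{proof}

\begin{corollary}\label{cor:flats}
Every box in $Y$ extends to a flat in $Y$, and at each endpoint the extension can avoid finitely many directions. Any two points of $Y$ are joined by a chain of segments in $Y$, each parallel to a factor.
\end{corollary}

\begin{proof}
For the first claim, extend one factor at a time by Lemma \ref{lem:ray}. For the second, let $x,y\in Y$. Apply the lemma at $x_v$, with $E$ the box spanned by $x^v$ and $y^v$. Going far out along the ray and then across $E$, we join $x$ to a point $y'\in Y$ which differs from $y$ only in the coordinate $v$. Now choose $w\neq v$, and apply the lemma at $y_w$ to the segment from $y^w$ to $y'^w$. This joins $y'$ to $y$.
\end{proof}

\section{The Extension Theorem}

From now on $f:Y\to Y'$ is a homeomorphism between cones of $\Gamma$ and $\Gamma'$.

\begin{theorem}[Extension Theorem]\label{thm:ext}
There are bijections $v\mapsto v'$ from $S$ to $S'$ and $\phi:\C\to\C'$, a number $\lambda>0$, and homotheties $f_v$ of $T_v$ onto $T'_{v'}$ of ratio $\lambda$, such that $F=\prod f_v$ extends $f$. Moreover $f_v$ takes the end $\xi$ to $\phi(\xi)$, and $b'_{\phi(\xi)}\circ F=\lambda b_\xi$.
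\end{theorem}

\subsection{Detecting the factors}

An \emph{orthant} at $x$ is a product of nondegenerate segments issuing from the points $x_v$. The next lemma is a case of the local structure theory of Kleiner and Leeb \cite[\S6]{KL}. We include a proof.

\begin{lemma}\label{lem:cell}
Let $M\subset T$ be homeomorphic to a closed $m$-ball with $m\ge s$, and let $x$ be an interior point of $M$. Then $m=s$, and near $x$ the set $M$ is a finite union of orthants at $x$.
\end{lemma}

\begin{proof}
Use the maximum metric, and choose $\delta>0$ with $d(x,\partial M)>3\delta$. The projection $M_v$ of $M$ is a compact subtree of $T_v$. Consider the segments from $x_v$ to points of $M_v$ at distance $2\delta$. By compactness they have only finitely many initial pieces of length $\delta$. Let $E_v$ be the union of these pieces.

Let $0<\epsilon<\delta$. Project each $M_v$ to a sufficiently dense finite subtree containing $x_v$, and take a simplicial approximation. This gives a simplicial map $\rho$ from $M$ to a triangulated product of finite trees, moving points by at most $\epsilon$. Let $c_\epsilon$ be the image of the fundamental chain of $M$ modulo $2$. Its support lies within $\epsilon$ of $M$.

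Let $\kappa:T\to M$ be a retraction, given by Tietze's theorem. As $\epsilon\to0$, the map $\kappa\rho$ tends uniformly to the identity. So it eventually has degree one over any given interior point $y$ of $M$, and then $y\in\kappa(\mathrm{supp}\,c_\epsilon)$. Hence $d(y,\mathrm{supp}\,c_\epsilon)\to0$. In particular $c_\epsilon\ne0$, so $m=s$.

The chain $c_\epsilon$ has no boundary in the open $2\delta$-ball about $x$. By the K\"unneth formula it is, in that ball, a sum of products of arcs whose endpoints are at distance $2\delta$ from the points $x_v$. So in the open $\delta$-ball its support is a union of top-dimensional cells of $\prod E_v$. There are finitely many such unions, and one of them occurs for arbitrarily small $\epsilon$. It coincides with $M$ in the open $\delta$-ball.
\end{proof}

\begin{lemma}\label{lem:segments}
There is a bijection $v\mapsto v'$ such that $f$ takes each $v$-segment in $Y$ onto a $v'$-segment.
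\end{lemma}

\begin{proof}
Both $Y$ and $Y'$ contain flats, so $s=s'$ by Lemma \ref{lem:cell}. Fix $y\in Y$ and consider germs at $y$ of subsets of $Y$. Call a germ \emph{large} if it is a finite intersection of germs of $s$-balls having $y$ as an interior point, and each of its representatives contains an $s$-ball.

Two orthant germs meet in a common face. So by Lemma \ref{lem:cell} every large germ contains an orthant germ. By Corollary \ref{cor:flats}, every orthant germ in $Y$ is the intersection of the germs of two flats in $Y$. Thus the orthant germs in $Y$ are exactly the minimal large germs, and $f$ preserves them.

An \emph{edge of type $v$} is the germ of a $v$-segment issuing from $y$. Each edge in $Y$ lies in a flat in $Y$. So the edges in $Y$ are exactly those intersections of two orthant germs in $Y$ which are germs of arcs. Hence $f$ preserves edges, and takes the $s$ edges of an orthant to the $s$ edges of its image.

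Let $e,e'$ be distinct edges in $Y$ of the same type. They lie in a common flat in $Y$, and there they complete the same $s-1$ edges to orthants. So $f(e)$ and $f(e')$ have the same type. We obtain a bijection $\pi_y:S\to S'$ describing the action on types at $y$.

Along a $v$-segment in $Y$ the value $\pi_y(v)$ is locally constant, so the image of the segment is parallel to a single factor. In a flat contained in $Y$, the lines parallel to $T_v$ whose images are parallel to a given factor form a closed set. By connectedness $\pi_y$ is constant on the flat. By Corollary \ref{cor:flats} it is constant on $Y$.
\end{proof}

\subsection{Proof of the Extension Theorem}

We first show that $f(x)_{v'}$ depends only on $x_v$. Let $x,y\in Y$ with $x_v=y_v=p$, and let $E$ be the box spanned by $x^v$ and $y^v$. Lemma \ref{lem:ray} gives three rays $r_1,r_2,r_3$ from $p$ in distinct directions. For large $t$ the boxes $\{r_i(t)\}\times E$ lie in $Y$. By Lemma \ref{lem:segments}, the $v'$-coordinate of $f$ has a constant value $q_i$ on the $i$th box. The tripod $\bigcup_i r_i[0,t]\times\{x^v\}$ lies in $Y$ and is mapped to a tripod parallel to $T'_{v'}$. So $f(x)_{v'}$ is the median of $q_1,q_2,q_3$. The same is true of $f(y)_{v'}$.

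Since $Y$ projects onto $T_v$, this defines $f_v:T_v\to T'_{v'}$. The same argument for $f^{-1}$ shows that $f_v$ is bijective. By Lemma \ref{lem:ray}, applied in another factor, every segment of $T_v$ is the projection of a $v$-segment in $Y$. So $f_v$ takes segments homeomorphically to segments. The bijection $F=\prod f_v$ extends $f$.

Two points of $T-Y$ lie in the same horoball exactly when they are joined in $T-Y$ by a chain of segments parallel to the factors. Indeed, within $H_\xi$ one can move each coordinate towards $\xi$ until the two points agree. Hence $F(H_\xi)=H'_{\phi(\xi)}$ for a bijection $\phi$.

Now $\beta_{\xi,v}(p)\le\beta_{\xi,v}(q)$ holds exactly when $(q,e)\in H_\xi$ implies $(p,e)\in H_\xi$ for every $e\in T^v$. Thus $f_v$ preserves the ordering of points by Busemann function, and takes the end $\xi$ to $\phi(\xi)$. Suppose that $d(p,q_1)=d(p,q_2)$ in $T_v$. Choose a cusp $\xi$ whose direction from $p$ differs from those of $q_1$ and $q_2$. Then $q_1$ and $q_2$ lie on one horocycle at $\xi$, and so their images lie on one horocycle at $\phi(\xi)$. The point $f_v(p)$ separates these images from $\phi(\xi)$. Therefore $d(f_vp,f_vq_1)=d(f_vp,f_vq_2)$.

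So $f_v$ preserves midpoints and is affine on each segment. It is thus a homothety, of some ratio $\lambda_v$. Finally $b'_{\phi(\xi)}\circ F=\sum\lambda_v\beta_{\xi,v}+c$ for a constant $c$, and this function is negative exactly where $\sum\beta_{\xi,v}$ is. Hence the $\lambda_v$ are equal and $c=0$. \qed

\section{Theorem A}

\begin{theorem}[Algebraicity]\label{thm:alg}
There are a field isomorphism $\sigma:L\to L'$ and an $L'$-isomorphism $\iota:{}^\sigma\G\to\G'$ such that $\phi=\iota\circ\sigma$ on $\C$. Moreover $\sigma$ restricts to an isomorphism $K\to K'$ which carries $S$ to $S'$.
\end{theorem}

By (\ref{eq:median}), the map $\phi$ determines $f$. Fix $v\in S$. For an isometry $g$ of $T_v$, write $\tilde g=f_v\,g\,f_v^{-1}$.

\subsection{The Local Lemma}

The next lemma is related to the action rigidity argument of Schwartz \cite{S2} and to Taback's Parallelogram Lemma \cite{Ta}, where discreteness also turns an approximate parallelogram into an exact one. Those arguments go on to chain parallelograms together. In a cone the chains would be infinitely long, and we use density in their place.

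\begin{lemma}[Local Lemma]\label{lem:local}
The isometry $\tilde z$ agrees on $f_v(B_0)$ with an element of $G'_{v'}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:basic} we may compose $F$ with an element of $\Gamma'^\omega$ so that $F(o)=o'$ and $\phi(\infty)$ is a constant cusp. We take this cusp as $\infty'$, with unipotent radical $\U'$. The cusp $\xi=\phi(0)$ touches $o'$, so the line from $\xi$ to $\infty'$ passes through $o'_{v'}$. After conjugating by an element of $\U'(F'_{v'})$ which fixes $o'_{v'}$, the description in \S\ref{sec:unip} applies with $\xi$ in the role of $0$. In particular the ends of $f_v(B_0)$ form the orbit $U'^0\xi$.

We also write $\tilde z$ for the isometry $FzF^{-1}$ of $T'$, which permutes the horoballs. The element $z$ is central in $\U$ and fixes $o$. So in each factor it fixes every point of the horocycle through $o$ centered at $\infty$. The corresponding statement therefore holds for $\tilde z$.

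Let $u\in\Gamma'^\omega\cap\U'(L')$ have image in $U'^0$. Then $\tilde z$ fixes $uo'$. So the cusp $u^{-1}\tilde zu\,\xi$ touches $o'$, and so does $\tilde z\xi$. Since $u$ fixes a neighborhood of $o'_{v'}$, these two cusps lie in the same direction from $o'_{v'}$. By Lemma \ref{lem:basic} they are equal. Write $\tilde z\xi=t\xi$ with $t\in\U'(F'_{v'})$, and note that $t$ fixes $o'_{v'}$. Lemma \ref{lem:dense} and continuity now give
\begin{equation}\label{eq:local}
\tilde z(u\xi)=u\,t\,\xi\qquad\text{for all }u\in U'^0 .
\end{equation}

The isometry $t^{-1}\tilde z$ of $T'_{v'}$ fixes the line from $\xi$ to $\infty'$ pointwise, and sends $u\xi$ to $(t^{-1}ut)\xi$. So $u$ and $t^{-1}ut$ fix the same points of this line. By (\ref{eq:fix}), $\nu(t^{-1}ut)=\nu(u)$. Write $t=\exp(W_1+W_2)$ in the weight decomposition, and take $u=\exp(cX)$ with $X\ne0$ in the first weight space. We get
\[
\tfrac12\big(\ell(c)+\ell([X,W_1])\big)\le\ell(c)+\ell(X)
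\]
whenever $\ell(c)$ is sufficiently negative. Hence $[X,W_1]=0$, and $t$ is central in $\U'(F'_{v'})$.

By (\ref{eq:local}), $\tilde z$ and $t$ agree on the ends of $f_v(B_0)$. Both fix $o'_{v'}$, so they agree on $f_v(B_0)$.
\end{proof}

\subsection{From half-trees to trees}

\begin{proposition}\label{prop:conj}
We have $f_v\,G_v^+f_v^{-1}=G'^+_{v'}$.
\end{proposition}

\begin{proof}
Say that $g\in G_v$ is \emph{algebraic on} $B\subset T_v$ if, for every bounded $E\subset B$, the map $\tilde g$ agrees on $f_v(E)$ with some element of $G'_{v'}$. Apply Lemma \ref{lem:local} to $f\circ\gamma$, where $\gamma\in\Gamma^\omega$. It shows that $\gamma z\gamma^{-1}$ is algebraic on $\gamma B_0$. By Lemma \ref{lem:dense}, it follows that
\begin{equation}\label{eq:half}
gzg^{-1}\text{ is algebraic on }gB_0\text{ for every }g\in G_v^+ .
\end{equation}

Choose $c\in F_v$ with $\ell(c)>0$, and put $\theta_\pm=c\pm\frac1{4c}$. Then $\ell(\theta_\pm)=\ell(c)$ and $\theta_+^2-\theta_-^2=1$. By (\ref{eq:torus}) and (\ref{eq:half}), both $gz(\theta_+^2)g^{-1}$ and $gz(\theta_-^2)g^{-1}$ are algebraic on $gB_t$, where $t>0$ is proportional to $\ell(c)$. We have $z(\theta_+^2)=z(\theta_-^2)\,z$ and $zB_t=B_t$. So $gzg^{-1}$ is algebraic on $gB_t$. Since $t$ is arbitrarily large, $gzg^{-1}$ is algebraic on $T_v$.

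An isometry of $T'_{v'}$ which agrees with an element of $G'_{v'}$ on every ball belongs to $G'_{v'}$. To see this, let $(g^j_n)_n$ represent it on the ball of radius $j$. For fixed $i\le j$, the isometries $g^i_n$ and $g^j_n$ differ by $o(d_n)$ uniformly on the ball of radius $i\,d_n$. So the diagonal sequence $g_n^{j(n)}$ represents it everywhere, provided that $j(n)\to\infty$ slowly enough along $\omega$.

Thus $\{g\in G_v^+:\tilde g\in G'_{v'}\}$ is a subgroup containing all $G_v^+$-conjugates of $z$. By Theorem \ref{thm:tits} it is $G_v^+$. By symmetry $G'^+_{v'}\subset f_vG_vf_v^{-1}$. So $f_vG_v^+f_v^{-1}$ is a subgroup of $\G'(F'_{v'})$ normalized by $G'^+_{v'}$, and Theorem \ref{thm:tits} shows that it contains $G'^+_{v'}$. The opposite inclusion follows by symmetry.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:alg} and Theorem A}

\noindent{\it Proof of Theorem \ref{thm:alg}.}
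By Theorem \ref{thm:BT}, the map $g\mapsto\tilde g$ is the restriction of an isomorphism $\theta_v=\iota_v\circ\sigma_v$ from $\G(F_v)$ to $\G'(F'_{v'})$.

The stabilizer in $G_v^+$ of a cusp is Zariski dense in the corresponding parabolic subgroup. For a constant cusp this is because the stabilizer contains a finite index subgroup of the $K_v$-points of the parabolic. Every other cusp is a translate of a constant one. Since $f_v$ takes $\xi$ to $\phi(\xi)$, we conclude that $\theta_v$ induces $\phi$ on $\C$.

Let $\Delta$ be the stabilizer of $\C$ in $\G(F_v)$. By (\ref{eq:rational}) we have $\Gamma^\omega\subset\Delta\subset\G(L)$, so $\Delta$ does not depend on $v$. The map $\theta_v$ takes $\Delta$ onto $\Delta'$. It is independent of $v$ on $\Delta$, since $\theta_v(g)$ acts on $\C'$ as $\phi g\phi^{-1}$. In the adjoint representation, $\mathrm{tr}\,\theta_v(g)=\sigma_v(\mathrm{tr}\,g)$.

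The traces of $\Delta$ generate $L$. Indeed, let $z^-\in\Gamma$ be the image of a nontrivial integral lower unipotent matrix under the map $SL_2\to\G$ of \S\ref{sec:unip}. Then $\mathrm{tr}(z(a)z^-)$ is a nonconstant polynomial in $a$ with rational coefficients. By taking finite differences, its values on $R$ generate the fraction field of $R$, which is $L$.

It follows that the maps $\sigma_v$ restrict to a single isomorphism $\sigma:L\to L'$. Passing to algebraic elements gives $\sigma(K)=K'$. The map $\iota_v$ takes the Zariski dense set $\sigma(\Gamma)$ of $K'$-points into $\G'(L')$. So it is defined over $L'$, and we take it as $\iota$.

It remains to compare the places. Let $v\in S$ be finite. The squares are closed in $K_v$, so an element of $K$ is a square in $F_v$ exactly when it is a square in $K_v$. The same holds at $v'$. As $\sigma_v$ is an isomorphism, the same elements of $K'$ are squares at the places $\sigma(v)$ and $v'$. By weak approximation these places are equal. By symmetry, and since $S$ and $S'$ contain all infinite places, $\sigma$ carries $S$ to $S'$. \qed

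\medskip\noindent{\it Proof of Theorem A.}
Let $\sigma_0=\sigma|_K$. The differential of $\iota$ is an isomorphism of Lie algebras ${}^{\sigma_0}\mathfrak g\otimes L'\to\mathfrak g'\otimes L'$. Its matrix is a sequence of matrices over $K'$, almost every one of which is an isomorphism ${}^{\sigma_0}\mathfrak g\to\mathfrak g'$. The groups are adjoint, so ${}^{\sigma_0}\G\cong\G'$ over $K'$. Since $\sigma_0(S)=S'$, the groups $\Gamma$ and $\Gamma'$ are abstractly commensurable. \qed

\section{Theorems B and C}

\subsection{Limits of maps}

In this section $\Gamma'=\Gamma$, and both cones are formed with the same ultrafilter and scales. For $g\in\G(K)$ put $\den(g)=\sum_{v\notin S}\log^+\|g\|_v$. We say that $c\in\Comm(\Gamma)$ is \emph{$(\epsilon,r)$-adapted} to a map $f:\Gamma\to\Gamma$ if the following hold.
\begin{enumerate}
\item[(i)] $d(f(\gamma)o,c\gamma o)\le\epsilon r$ whenever $d(o,\gamma o)\le r$.
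\item[(ii)] For each $\xi\in\Xi$, the constant $b_{c\xi}\circ c-b_\xi$ has absolute value at most $\epsilon r$.
\item[(iii)] If $c\in\G(K)$, then $\den(c)\le\epsilon r$.
\end{enumerate}

\begin{lemma}\label{lem:exist}
Suppose that maps $f_n:\Gamma\to\Gamma$ induce a homeomorphism of $Y$, and let $\epsilon>0$. Then for almost every $n$ some commensurator is $(\epsilon,d_n)$-adapted to $f_n$.
\end{lemma}

\begin{proof}
Let $F,\phi,\sigma,\iota$ be given by Theorems \ref{thm:ext} and \ref{thm:alg}. We first show that $\phi$ is a limit of maps $\phi_n$ of $\B(K)$.

For $x\in X$ and $v\in S$, move $x$ out of the horoballs by changing a coordinate other than $x_v$. This gives $\gamma\in\Gamma$ with $d(\gamma o_v,x_v)=O(1)$ and $|\gamma|=O(1+d(o,x))$. Define $F_n(x)_{v'}=(f_n(\gamma)o)_{v'}$. Then $F$ is the limit of the $F_n$. For $\xi\in\B(K)$, let $x$ be a point nearest to $o$ with $b_\xi(x)\le-d_n$. Let $\phi_n(\xi)$ be the center of the horoball containing $F_n(x)$, and choose it arbitrarily if there is none. Then $\phi((\xi_n))=(\phi_n(\xi_n))$ for every cusp.

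Next we show that $\sigma$ fixes every sequence of integers in $L$. Let $Z'=(Z'_n)$ be the image of $Z$ under the differential of $\iota\circ\sigma$. For a sequence of integers $a\in L$,
\[
\phi(z(a)\cdot0)=\exp(\sigma(a)Z')\cdot\phi(0).
\]
The group $\exp(LZ')$ acts freely on the orbit of $\phi(0)$. So $\sigma(a)=a$ exactly when, for almost every $n$,
\begin{equation}\label{eq:test}
\phi_n(z(a_n)\cdot0)=\exp(a_nZ'_n)\cdot\phi_n(0).
\end{equation}
Suppose that $\sigma(a)\ne a$. We may take $a_n>0$. Let $j_n\in[1,a_n]$ be the least integer for which (\ref{eq:test}) fails in place of $a_n$. Then $\sigma(j-1)=j-1$ but $\sigma(j)\ne j$, which is absurd.

Hence $\sigma$ acts termwise by $\sigma_0=\sigma|_K$. As in the proof of Theorem A, $\iota\circ\sigma$ is then a sequence of commensurators $c_n$. We can write $c_n=g_nc_0$ with $c_0$ fixed and $(g_n)\in\G(L)$. So the $c_n$ induce an isometry $c$ of $T$, which acts on the cusps by $\phi$. By (\ref{eq:median}), $c=F$ on $Y$. Since $Y$ contains flats and projects onto every factor, $c=F$ on $T$.

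If (i) failed for almost every $n$, a sequence of counterexamples would give a point of $Y$ at which $c\ne F$. Condition (ii) follows from $b_{\phi(\xi)}\circ F=\lambda b_\xi$, where now $\lambda=1$. Finally suppose that $c_n\in\G(K)$. Choose $\gamma\in\Gamma^\omega$ with $\gamma^{-1}c\,o=o$. Then $\gamma^{-1}c$ takes $\Xi$ to cusps touching $o$, and these lie in $\B(k)$. By (\ref{eq:rational}), $\gamma^{-1}c\in\G(k)$. So $\den(c_n)=\den(\gamma_n^{-1}c_n)=o(d_n)$.
\end{proof}

\begin{lemma}\label{lem:unique}
There are $\epsilon_0,r_0>0$ with the following property. Let $r_0\le r\le r'\le2r$. If $c$ is $(\epsilon_0,r)$-adapted and $c'$ is $(\epsilon_0,r')$-adapted to the same map, then $c=c'$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples $c_n\ne c'_n$ with $\epsilon_n\to0$ and $r_n\to\infty$, and form the cone with scales $r_n$. By (i), the limit of $c_n^{-1}c'_n$ fixes every point of $Y$ at distance less than $1$ from $o$. So it preserves each factor. By Lemma \ref{lem:basic}, it fixes the ball of radius $\frac13$ about $o_v$ in each $T_v$.

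Let $\xi\in\Xi$, and let $x_n$ be obtained by moving one coordinate of $o$ a distance $r_n/3$ towards $\xi$. Then $d(c_nx_n,c'_nx_n)=o(r_n)$. By (ii), these two points lie at depth $r_n/3+o(r_n)$ in the horoballs at $c_n\xi$ and $c'_n\xi$ respectively. Horoballs are disjoint, so $c_n\xi=c_n'\xi$. This holds for all $\xi\in\Xi$, so $c_n=c'_n$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:uniform}
Let $f_i:\Gamma\to\Gamma$ and $r_i\ge0$ be given for $i\in I$. Suppose that $(f_{i_n})$ induces a homeomorphism of the cone for every $\omega$, every sequence $(i_n)$, and all scales $d_n\to\infty$ with $d_n\ge r_{i_n}$. Then there are $c_i\in\Comm(\Gamma)$ with the following property. For each $\epsilon>0$ there is $r(\epsilon)$ such that $c_i$ is $(\epsilon,r)$-adapted to $f_i$ for all $i$ and all $r\ge\max(r_i,r(\epsilon))$.
\end{proposition}

\begin{proof}
For each $\epsilon\le\epsilon_0$ there is $r(\epsilon)\ge r_0$ such that some commensurator is $(\epsilon,r)$-adapted to $f_i$ whenever $r\ge\max(r_i,r(\epsilon))$. Otherwise a sequence of counterexamples would contradict Lemma \ref{lem:exist}. By Lemma \ref{lem:unique}, this commensurator depends on neither $r$ nor $\epsilon$.
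\end{proof}

\subsection{Proof of Theorem B}

Apply Proposition \ref{prop:uniform} to a single SBE $f$, with $r_i=0$. By (i), $f$ is sublinearly close to a commensurator. Now suppose that a commensurator $c$ is sublinearly close to the identity. For large $r$, both $c$ and $1$ are $(\epsilon_0,r)$-adapted to the identity map. So $c=1$ by Lemma \ref{lem:unique}. \qed

\subsection{Proof of Theorem C}

Let $f:\Lambda\to\Gamma$ be an SBE with inverse $\bar f$. For $x\in\Lambda$ put $f_x(\gamma)=f(x\bar f(\gamma))$ and $r_x=|x|$. A sequence with $|x_n|=O(d_n)$ acts isometrically on the cone of $\Lambda$, so Proposition \ref{prop:uniform} applies. The resulting commensurator $c_x$ represents the class of $f_x$ in $SBE(\Gamma)$. By Theorem B, $x\mapsto c_x$ is a homomorphism. Condition (i) at $\gamma=1$ gives
\begin{equation}\label{eq:orbit}
d(f(x)o,c_xo)=o(|x|).
\end{equation}
Since $|f(x)|$ grows linearly in $|x|$, the kernel $N$ is finite.

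Let $\Lambda_0$ be the intersection of the image with $\G(K)$. It has finite index in the image, so it is finitely generated. Let $g\in\Lambda_0$. By (iii), $\den(g^m)=o(m)$. So the eigenvalues of $g$ are integral at every place $v\notin S$.

It follows that $\Lambda_0$ is bounded at such a place. Indeed, pass to a finite extension of $K_v$ over which $\Lambda_0$ is block triangular with absolutely irreducible blocks. The traces of each block are integral, so the blocks are bounded by Burnside's theorem. A change of basis then makes the finitely many generators and their inverses integral.

The group $\Lambda_0$ is already integral at all but finitely many places. Hence $\Lambda_1=\Lambda_0\cap\Gamma$ has finite index in $\Lambda_0$, and so in the image of $\Lambda$.

Every $\gamma\in\Gamma$ lies within $o(|\gamma|)$ of some $f(x)$ with $|x|=O(|\gamma|)$. By (\ref{eq:orbit}), $d(\gamma,\Lambda_1)=o(|\gamma|)$. If $\gamma$ is a shortest element of its coset $\Lambda_1\gamma$, then $d(\gamma,\Lambda_1)=|\gamma|$. So the shortest coset representatives have bounded length, and $\Lambda_1$ has finite index in $\Gamma$. Thus $\Lambda/N$ and $\Gamma$ are abstractly commensurable. \qed

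\begin{thebibliography}{LMR}

\bibitem[Bo]{Bo} A. Borel, Some finiteness properties of adele groups over number fields, {\it Publ. Math. IH\'ES} 16 (1963).

\bibitem[BT]{BT} A. Borel and J. Tits, Homomorphismes ``abstraits'' de groupes alg\'ebriques simples, {\it Ann. of Math.} 97 (1973).

\bibitem[C1]{C1} Y. Cornulier, Dimension of asymptotic cones of Lie groups, {\it J. Topol.} 1 (2008).

\bibitem[C2]{C2} Y. Cornulier, On sublinear bilipschitz equivalence of groups, arXiv:1702.06618.

\bibitem[D]{D} C. Dru\c{t}u, Quasi-isometric classification of non-uniform lattices in semisimple groups of higher rank, {\it Geom. Funct. Anal.} 10 (2000).

\bibitem[DP]{DP} A. Dyubina and I. Polterovich, Explicit constructions of universal $\R$-trees and asymptotic geometry of hyperbolic spaces, {\it Bull. London Math. Soc.} 33 (2001).

\bibitem[E]{E} A. Eskin, Quasi-isometric rigidity of nonuniform lattices in higher rank symmetric spaces, {\it J. Amer. Math. Soc.} 11 (1998).

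\bibitem[FM]{FM} B. Farb and L. Mosher, A rigidity theorem for the solvable Baumslag--Solitar groups, {\it Invent. Math.} 131 (1998).

\bibitem[FS]{FS} B. Farb and R. Schwartz, The large-scale geometry of Hilbert modular groups, {\it J. Differential Geom.} 44 (1996).

\bibitem[G]{G} I. Grayevsky, Sublinear rigidity of lattices in semisimple Lie groups, arXiv:2301.05086.

\bibitem[KL]{KL} B. Kleiner and B. Leeb, Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings, {\it Publ. Math. IH\'ES} 86 (1997).

\bibitem[KT]{KT} L. Kramer and K. Tent, Asymptotic cones and ultrapowers of Lie groups, {\it Bull. Symbolic Logic} 10 (2004).

\bibitem[LMR]{LMR} A. Lubotzky, S. Mozes and M. S. Raghunathan, The word and Riemannian metrics on lattices of semisimple groups, {\it Publ. Math. IH\'ES} 91 (2000).

\bibitem[M]{M} G. A. Margulis, {\it Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

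\bibitem[S1]{S1} R. Schwartz, The quasi-isometry classification of rank one lattices, {\it Publ. Math. IH\'ES} 82 (1995).

\bibitem[S2]{S2} R. Schwartz, Quasi-isometric rigidity and Diophantine approximation, {\it Acta Math.} 177 (1996).

\bibitem[Ta]{Ta} J. Taback, Quasi-isometric rigidity for $PSL_2(\Z[1/p])$, {\it Duke Math. J.} 101 (2000).

\bibitem[Ti]{Ti} J. Tits, Algebraic and abstract simple groups, {\it Ann. of Math.} 80 (1964).

\bibitem[W]{W} K. Wortman, Quasi-isometric rigidity of higher rank $S$-arithmetic lattices, {\it Geom. Topol.} 11 (2007).

\end{thebibliography}
\end{document}
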